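# Smooth representations of p-adic groups: rigidity under restriction to a lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a cocompact lattice in a simple $p$-adic group $G$. We study smooth representations of $G$ as abstract $\mathbb C[\Gamma]$-modules. Up to characters of $G$ trivial on $\Gamma$, an irreducible representation which is not supercuspidal is determined by this module. For representations with unitary cuspidal support, restriction to $\Gamma$ preserves extension groups in all degrees but one, with the same proviso about characters. We deduce a local rigidity theorem for infinite-dimensional representations of $\Gamma$.

## Introduction

Let $F$ be a non-Archimedean local field, and let $G$ be the group of rational points of a connected, isotropic, almost $F$-simple group. Examples are $\mathrm{SL}_m(D)$ and $\mathrm{PGL}_m(D)$, where $m\geq2$ and $D$ is a central division $F$-algebra. Let $\Gamma$ be a cocompact lattice in $G$. This article asks how much of a smooth complex representation of $G$ can be recovered from the action of $\Gamma$ alone, with no topology and no inner product.

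For supercuspidal representations the theory of types gives the answer. They are compactly induced. This was proved by Bushnell and Kutzko [2] for $\mathrm{GL}_n(F)$, by Sécherre and Stevens [18] for $\mathrm{GL}_m(D)$, and recently by Nie [12] in general. If $\Gamma$ is torsion-free they are therefore free $\mathbb C[\Gamma]$-modules, and only the formal degree survives. We show that all other irreducible representations behave in the opposite way.

The lattice cannot detect characters of $G$ which are trivial on it. We therefore introduce the closure $H$ of $\Gamma G^+$, where $G^+$ is generated by the unipotent radicals of the parabolic subgroups. If $G$ is simply connected, then $H=G$.

**Theorem.** *Let $\pi,\pi'$ be smooth representations of $G$ of finite length.*

*(i) Suppose that neither has a supercuspidal subquotient. If they are isomorphic as $\mathbb C[\Gamma]$-modules, they are isomorphic as representations of $H$. If moreover $\pi$ is irreducible, then $\mathrm{End}_\Gamma(\pi)=\mathrm{End}_H(\pi)$.*

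*(ii) Suppose that all irreducible subquotients of $\pi$ have cuspidal support $(M,\rho)$ with $\rho$ unitary, and that $\pi'$ is tempered. Let $c$ be the dimension of the split centre of $M$. Then the restriction map*
$$\mathrm{Ext}^i_H(\pi,\pi')\longrightarrow \mathrm{Ext}^i_{\mathbb C[\Gamma]}(\pi,\pi')$$
*is bijective for every $i\neq c$.*

*(iii) Suppose that $\pi$ is as in (ii), that $c\geq2$ and that $H=G$. Then every deformation of the $\mathbb C[\Gamma]$-module $\pi$ over a finite-dimensional local $\mathbb C$-algebra extends uniquely to a smooth representation of $G$.*

These are Theorem 2.3, Theorem 4.4 and Corollary 5.3. There is no condition on the characteristic, on the residual characteristic or on the depth. Assertion (iii) also holds at a very general point of every Bernstein component of dimension at least $2$. When $\pi$ is parabolically induced from $\rho$, we describe the cokernel in degree $c$ by automorphic trilinear forms. This shows that the condition $c\geq2$ cannot be removed.

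The closest earlier result concerns Hilbert spaces. Cowling and Steger [6] proved, for real semisimple groups, that irreducible unitary representations outside the discrete series remain irreducible and distinct on an irreducible lattice (see also [1]). Assertion (i) is an algebraic counterpart. It applies to non-unitary representations, and also to the non-supercuspidal discrete series, which the unitary theory leaves out. Assertion (ii) is an analogue, with infinite-dimensional coefficients, of the vanishing theorem of Garland [7] and Casselman [4]. Assertion (iii) contrasts with rank one, where principal series belong to large families of representations of free groups, such as those of Kuhn and Steger [9].

The proofs go as follows.

1. As in [4] and [6], Frobenius reciprocity replaces $\Gamma$ by $G$, and $\pi'$ by the tensor products $\tau\otimes\pi'$ with $\tau$ occurring in $C^\infty(\Gamma\backslash G)$ (Section 1).
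2. If $\tau$ is not a character, tensoring with it slows the growth of matrix coefficients. This idea is taken from [6]. Here it gives a filtration on which any $\Gamma$-map agrees with an $H$-map up to lower order terms (Section 2).
3. The support projections of Meyer and Solleveld [11] allow us to write an arbitrary invariant trilinear form, on a finitely generated piece, as a convergent integral of matrix coefficients. The form can therefore be deformed along the unitary unramified twists of $\rho$ (Section 3).
4. It follows that a certain coherent sheaf on the torus of unramified characters of $M$ is free near the origin. Its Koszul cohomology is then concentrated in degree $c$ (Section 4).

Steps 3 and 4 belong to the circle of Ext-vanishing questions raised by Prasad [14]. See Cai and Fan [3] for triple products on $\mathrm{GL}_2$, and Chen [5] for Gan–Gross–Prasad pairs. Integrals of matrix coefficients are studied as invariant forms in [16].

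The results stop short of a full superrigidity theorem, in two ways. We do not characterise the $\mathbb C[\Gamma]$-modules which come from $G$: assertion (iii) concerns formal neighbourhoods only. And we do not prove (ii) or (iii) for every non-unitary cuspidal support. In particular they remain open when $\pi$ is a non-supercuspidal discrete series representation.

## Notation and conventions

Representations of closed subgroups of $G$ are smooth and complex, and extension groups are taken in the smooth category. For the discrete group $\Gamma$ this is the category of all $\mathbb C[\Gamma]$-modules.

We write $\pi^\vee$ for the contragredient of $\pi$. A *coefficient* of $\pi$ is a function $g\mapsto\langle\pi(g)v,\lambda\rangle$ with $\lambda\in\pi^\vee$. The functors $i_P$ and $r_P$ are normalised parabolic induction and restriction.

We use freely the following results of Bernstein (see [15], and [17] for the last one): the smooth category is Noetherian and has finitely generated projective generators; $i_P$ is left adjoint to $r_{\bar P}$; and the category has finite homological dimension.

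Let $X$ be the building of $G$. Fix a special vertex $o$, with stabiliser $K$, and put $|g|=d(o,go)$. Fix a Haar measure on $G$.

## 1. Preliminaries

In this section we reduce the problem to one about tensor products, and recall some estimates for coefficients.

**1.1.** The subgroup $G^+$ is closed and normal. The quotient $G/G^+$ is compact and abelian, and it is trivial in the simply connected case [10, I.2.3.1]. Put
$$A=C^\infty(\Gamma\backslash G),\qquad A_0=C^\infty(H\backslash G).$$

The representation $A$ is admissible and unitary, hence semisimple, and $A_0$ is a sum of unitary characters. A finite-dimensional representation of $G$ has an open normal kernel, which therefore contains $G^+$. So every finite-dimensional subrepresentation of $A$ lies in $A_0$, and
$$A=A_0\oplus A_1,\qquad A_1=\bigoplus_{j}\tau_j, \tag{1.1}$$
where the $\tau_j$ are irreducible, unitary and infinite-dimensional.

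**Lemma 1.1.** *Let $\pi$ be a finitely generated representation of $G$, and $\pi'$ any representation. Then*
$$\mathrm{Ext}^i_\Gamma(\pi,\pi')=\mathrm{Ext}^i_H(\pi,\pi')\oplus\bigoplus_j\mathrm{Ext}^i_G(\pi,\tau_j\otimes\pi'),$$
*and the inclusion of the first summand is the restriction map.*

*Proof.* Let $Q$ be $\Gamma$ or $H$. Smooth induction from $Q$ to $G$ is exact and is right adjoint to the exact functor of restriction. As $Q\backslash G$ is compact, it sends $\pi'$ to $C^\infty(Q\backslash G)\otimes\pi'$. Hence
$$\mathrm{Ext}^i_Q(\pi,\pi')=\mathrm{Ext}^i_G(\pi,C^\infty(Q\backslash G)\otimes\pi'),$$
and restriction corresponds to the inclusion $A_0\subset A$. Finally $\pi$ has a resolution by finitely generated projectives, so $\mathrm{Ext}^i_G(\pi,-)$ commutes with direct sums. ∎

In degree $0$, a $\Gamma$-map $T$ corresponds to the $G$-map $\widetilde T:\pi\to A\otimes\pi'$ given by
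$$\widetilde T(v)(g)=\pi'(g)^{-1}T\pi(g)v .$$
In particular $T(v)=\widetilde T(v)(1)$.

**1.2.** For $s\in\mathbb R$, let $\mathcal C_s$ be the class of representations of finite length all of whose coefficients are $O(e^{s|g|})$. It is stable under subquotients, finite direct sums and twists by unitary characters.

**Lemma 1.2.** *Let $\pi$ be a representation of $G$ of finite length.*

*(i) It belongs to $\mathcal C_s$ for some $s$.*

*(ii) It belongs to $\mathcal C_s$ for all $s$ if and only if it is supercuspidal.*

*(iii) If it is irreducible, unitary and infinite-dimensional, it belongs to $\mathcal C_{-\varepsilon}$ for some $\varepsilon>0$.*

*Proof.* Fix a maximal split torus whose apartment contains $o$. Let $\Lambda^+$ be the monoid of values of its dominant cocharacters at a uniformiser. Then $G=C\Lambda^+C$ for a compact set $C$. Choose generators $a_1,\dots,a_t\neq1$ of $\Lambda^+$. As the dominant cone contains no line, the length of $\prod a_i^{k_i}$ lies between two positive multiples of $\sum k_i$.

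There are arbitrarily small compact open subgroups $J$ with an Iwahori decomposition. If $e_J$ is the average over such a $J$, the map $a\mapsto e_J\pi(a)e_J$ is multiplicative on $\Lambda^+$. Let $u_i$ be its value at $a_i$, an endomorphism of the finite-dimensional space $\pi^J$. A smooth vector has finitely many translates under a compact set. So for any coefficient $f$, and $J$ small enough,
$$\Big|f\Big(x\prod a_i^{k_i}\,y\Big)\Big|\leq \mathrm{const}\cdot\prod\|u_i^{k_i}\|,\qquad x,y\in C. \tag{1.2}$$

Since $\pi$ and $\pi^\vee$ are finitely generated, all coefficients are linear combinations of translates of finitely many of them. Thus (1.2) gives (i).

If $\pi$ lies in every $\mathcal C_s$, each $u_i$ is nilpotent. By (1.2) the coefficients then have compact support, so $\pi$ is supercuspidal. The converse is clear.

In case (iii) the Hilbert completion of $\pi$ has no nonzero $G^+$-fixed vector, since $G/G^+$ is abelian. Its coefficients tend to $0$ at infinity by the theorem of Howe and Moore [8]. Each $u_i$ therefore has spectral radius less than $1$, and (1.2) concludes. ∎

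**1.3.** Let $\Xi$ be the Harish-Chandra function of $G$. A representation of finite length is *tempered* if each coefficient is $O(\Xi(g)(1+|g|)^k)$ for some $k$. This class is stable under subquotients and extensions, and contains $i_P\rho$ for $\rho$ unitary supercuspidal [19, III.2]. By [19, Lemme II.1.5],
$$\int_G \Xi(g)^2(1+|g|)^k e^{-\varepsilon|g|}\,dg<\infty\qquad\text{for all } k\geq 0,\ \varepsilon>0. \tag{1.3}$$

## 2. Intertwining operators

In this section we prove assertion (i) of the theorem.

**2.1.** Let $\pi$ have finite length.

**Definition 2.1.** For $s\in\mathbb R$, let $F^s\pi$ be the smallest subrepresentation of $\pi$ such that $\pi/F^s\pi\in\mathcal C_s$.

It exists because $\pi/(U\cap U')$ embeds in $\pi/U\oplus\pi/U'$. The filtration decreases with $s$, and it is zero for large $s$ by Lemma 1.2(i). It becomes stationary as $s\to-\infty$, with supercuspidal quotient by Lemma 1.2(ii). So if $\pi$ has no supercuspidal subquotient, then $F^s\pi=\pi$ for $s$ small enough.

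Call a linear map $T:\pi\to\pi'$ *filtered* if $T(F^s\pi)\subset F^s\pi'$ for all $s$. Call it *contracting* if there is an $\varepsilon>0$ such that $T(F^{s-\varepsilon}\pi)\subset F^s\pi'$ for all $s$. Contracting maps are filtered. They are stable under sums and under composition with filtered maps on either side.

**Proposition 2.2.** *Let $\pi,\pi'$ have finite length. Every $\Gamma$-map $T:\pi\to\pi'$ is a sum $T_0+T_1$, where $T_0$ is filtered and $H$-equivariant, and $T_1$ is contracting.*

*Proof.* Decompose $\widetilde T=\widetilde T_0+\widetilde T_1$ according to (1.1). Then $T_0$ is $H$-equivariant. Fix $s$ and put $\pi'_s=\pi'/F^s\pi'$.

The image of $\pi$ in $A_0\otimes\pi'_s$ lies in a finite sum of unitary twists of $\pi'_s$. It therefore belongs to $\mathcal C_s$, so $\widetilde T_0$ maps $F^s\pi$ into $A_0\otimes F^s\pi'$. Evaluating at $1$ shows that $T_0$ is filtered.

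The image of $\widetilde T_1$ lies in $\tau\otimes\pi'$ for a finite sum $\tau$ of the $\tau_j$. By Lemma 1.2(iii) we have $\tau\in\mathcal C_{-\varepsilon}$ for some $\varepsilon>0$, which does not depend on $s$. Let $\sigma$ be the image of $\pi$ in $\tau\otimes\pi'_s$.

The elements of $\tau^\vee\otimes(\pi'_s)^\vee$ restrict to a subrepresentation of $\sigma^\vee$ which separates the points of $\sigma$. As $\sigma$ is admissible, this subrepresentation is all of $\sigma^\vee$. So every coefficient of $\sigma$ is a finite sum of products of a coefficient of $\tau$ and a coefficient of $\pi'_s$. Hence $\sigma\in\mathcal C_{s-\varepsilon}$, and $\widetilde T_1$ maps $F^{s-\varepsilon}\pi$ into $\tau\otimes F^s\pi'$. Evaluate at $1$ again. ∎

**2.2.** We can now compare isomorphism classes.

**Theorem 2.3.** *Let $\pi,\pi'$ have finite length and no supercuspidal subquotient.*

*(i) If $\pi$ and $\pi'$ are isomorphic over $\Gamma$, they are isomorphic over $H$.*

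*(ii) If $\pi$ is irreducible, then $\mathrm{End}_\Gamma(\pi)=\mathrm{End}_H(\pi)$.*

*(iii) If $\sigma$ is supercuspidal of finite length, then $\mathrm{Hom}_\Gamma(\pi,\sigma)=0$.*

*Proof.* Let $T:\pi\to\pi'$ and $S:\pi'\to\pi$ be inverse $\Gamma$-maps. By Proposition 2.2, the endomorphism $1-S_0T_0$ is contracting. The filtration of $\pi$ goes from $\pi$ to $0$ over a bounded interval, so a contracting endomorphism is nilpotent. Thus $S_0T_0$ is invertible. So is $T_0S_0$, and $T_0$ is an isomorphism over $H$.

Suppose that $\pi$ is irreducible. For any $\varepsilon>0$ there is an $s$ with $F^s\pi=0$ and $F^{s-\varepsilon}\pi=\pi$. So a contracting endomorphism is zero, which gives (ii).

In (iii) we have $F^s\sigma=0$ for all $s$, so every filtered map from $\pi$ to $\sigma$ is zero. ∎

## 3. Trilinear forms

Throughout this section $\tau$ is an infinite-dimensional irreducible unitary representation, $\pi'$ is tempered of finite length, and $V=\tau\otimes\pi'$. We show that invariant forms on suitable finitely generated pieces of $V$ can be deformed.

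**3.1.** We first recall a result of Meyer and Solleveld [11, Definition 2.1 and Theorem 2.12]. The *hull* of two facets is the intersection of the apartments containing both. A subcomplex is *convex* if it contains the hull of any two of its facets. The building is an increasing union of finite convex subcomplexes.

A family $(e_x)$ of idempotent endomorphisms of the space of a representation, indexed by the vertices of $X$, is *consistent* if:

(a) $e_x$ and $e_y$ commute when $x$ and $y$ are vertices of a common facet;

(b) $e_xe_ze_y=e_xe_y$ when $z$ lies in the hull of $x$ and $y$ and shares a facet with $x$;

(c) $e_{gx}=ge_xg^{-1}$ for all $g\in G$.

For a facet $\mathfrak f$, let $e_{\mathfrak f}$ be the product of the $e_x$ over its vertices. The result states that, for a finite convex subcomplex $\Sigma$, the operator
$$\sum_{\mathfrak f\subset\Sigma}(-1)^{\dim\mathfrak f}e_{\mathfrak f}$$
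is a projection onto the sum of the images of the $e_x$, for $x\in\Sigma$.

Let $U_x^{(n)}$, $n\geq0$, be the compact open subgroups of Schneider and Stuhler [17]. For fixed $x$ they decrease to $1$. For fixed $n$, the averages over these groups form a consistent family on any representation [11, §2.2].

**3.2.** Fix $n$. Let $e_x$ be the tensor product of the average over $U_x^{(n)}$ on $\tau$ and the average over $U_x^{(n)}$ on $\pi'$. Conditions (a), (b) and (c) pass to tensor products, so $(e_x)$ is a consistent family on $V$. Put
$$V_n=\sum_x e_xV .$$

Each $e_x$ has finite rank, and there are finitely many orbits of vertices. So $V_n$ is a finitely generated subrepresentation, and $V$ is the increasing union of the $V_n$. For $v\in V_n$ and every large enough finite convex $\Sigma$,
$$v=\sum_{\mathfrak f\subset\Sigma}(-1)^{\dim\mathfrak f}e_{\mathfrak f}v. \tag{3.1}$$

Moreover each $e_{\mathfrak f}$ is a finite sum of the form
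$$e_{\mathfrak f}(v)=\sum_k\lambda_k(v)\,v_k,\qquad v_k\in V_n,\quad \lambda_k\in\tau^\vee\otimes\pi'^\vee. \tag{3.2}$$

**3.3.** Let $Q$ be a parabolic subgroup with Levi factor $M$, and $\rho$ an irreducible unitary supercuspidal representation of $M$. After conjugation we may assume that $o$ lies in the apartment of a maximal split torus of $M$. Let $\Psi$ be the complex torus of unramified characters of $M$, and $\Psi_u$ the subgroup of unitary ones.

Restriction of functions to $K$ realises all the contragredients $i_Q(\rho\psi)^\vee$, for $\psi\in\Psi_u$, on one space $I$. Write $I_\psi(g)$ for the action of $g$. It is independent of $\psi$ when $g\in K$.

Let $a\in I$, and let $b$ be a linear form on $I$ fixed by an open subgroup of $K$. Then $b(I_\psi(g)a)$ is continuous in $\psi$, and
$$|b(I_\psi(g)a)|\leq C_{a,b}\,\Xi(g)\qquad\text{for all } g\in G,\ \psi\in\Psi_u. \tag{3.3}$$
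To see this, write the coefficient as an integral over $K$. Taking the absolute value of the integrand removes $\psi$. The coefficients of $\rho^\vee$ are bounded by multiples of the Harish-Chandra function of $M$, and the resulting integral is $\Xi(g)$ by [19, Lemme II.1.6].

Let $B_\psi$ be the space of bilinear forms on $V_n\times I$ which are invariant when $G$ acts on $I$ through $I_\psi$. Thus
$$B_\psi=\mathrm{Hom}_G(V_n,i_Q(\rho\psi)).$$
It is finite-dimensional, because $V_n$ is finitely generated and the target is admissible.

**Proposition 3.1.** *We have $\dim B_\psi\geq\dim B_1$ for all $\psi$ in a neighbourhood of $1$ in $\Psi_u$.*

*Proof.* Let $\mathcal F$ be a set of representatives for the finitely many orbits of facets, and $G_{\mathfrak f}$ the stabiliser of $\mathfrak f$. For $\ell\in B_1$ and $\psi\in\Psi_u$, put
$$\ell_\psi(v,a)=\sum_{\mathfrak f\in\mathcal F}\frac{(-1)^{\dim\mathfrak f}}{\mathrm{vol}(G_{\mathfrak f})}\int_G\ell\big(e_{\mathfrak f}g^{-1}v,\ I_\psi(g^{-1})a\big)\,dg .$$

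By (3.2), the integrand is a finite sum of terms
$$\lambda_k(g^{-1}v)\cdot\ell(v_k,I_\psi(g^{-1})a).$$
The first factor is a sum of products of a coefficient of $\tau$ and a coefficient of $\pi'$. By Lemma 1.2(iii) it is $O(e^{-\varepsilon|g|}\Xi(g)(1+|g|)^r)$ for some $\varepsilon>0$ and some $r$. The form $\ell(v_k,\cdot)$ is fixed by the stabiliser of $v_k$ in $K$, so (3.3) bounds the second factor.

By (1.3), the integrand is dominated by an integrable function independent of $\psi$. So $\ell_\psi(v,a)$ is well defined and continuous in $\psi$. The invariance of the Haar measure gives $\ell_\psi\in B_\psi$.

Now take $\psi=1$. Since $\ell$ is invariant, the integrand equals $\ell(e_{g\mathfrak f}v,a)$. Hence
$$\ell_1(v,a)=\sum_{\mathfrak f\subset X}(-1)^{\dim\mathfrak f}\ell(e_{\mathfrak f}v,a),$$
and the series converges absolutely. Summing it over an exhaustion by finite convex subcomplexes and using (3.1), we get $\ell_1=\ell$.

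Finally let $\ell^1,\dots,\ell^d$ be a basis of $B_1$. Choose pairs $(w_j,a_j)\in V_n\times I$ such that $\det(\ell^i(w_j,a_j))\neq0$. By continuity $\det(\ell^i_\psi(w_j,a_j))\neq0$ for $\psi$ near $1$, and the forms $\ell_\psi^i$ are then linearly independent. ∎

## 4. Extensions

In this section we deduce assertion (ii) of the theorem. We keep the notation of Section 3.

**4.1.** Let $M^0$ be the subgroup of $M$ generated by its compact subgroups. The quotient $L=M/M^0$ is free abelian of rank $c$. The ring $R=\mathbb C[L]$ is the ring of regular functions on $\Psi$. Write $\mathfrak m_\psi$ for the maximal ideal at $\psi$.

The restriction of $\rho$ to $M^0$ is a finite direct sum of irreducible representations with compactly supported coefficients. Such a representation is projective, and its isotypic part in any representation of $M^0$ has a complement in which it does not occur as a subquotient [15].

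For a representation $W$ of $M$, put
$$\Phi(W)=\mathrm{Hom}_{M^0}(\rho,W).$$
It is an $R$-module, where $m\in M$ sends $f$ to $m\circ f\circ\rho(m)^{-1}$. The functor $\Phi$ is exact and commutes with direct sums and increasing unions.

**Lemma 4.1.** *Let $W$ be a representation of $M$.*

*(i) We have $\mathrm{Ext}^i_M(\rho,W)=\mathrm{Ext}^i_R(R/\mathfrak m_1,\Phi(W))$.*

*(ii) If $W$ is finitely generated, then $\Phi(W)$ is a finitely generated $R$-module.*

*(iii) The dual of $\Phi(W)/\mathfrak m_\psi\Phi(W)$ is $\mathrm{Hom}_M(W,\rho\psi)$.*

*Proof.* The functor $E\mapsto\rho\otimes_{\mathbb C}E$, from $R$-modules to representations of $M$, is exact and is left adjoint to $\Phi$. This gives (i).

For (ii), exactness reduces us to the case where $W$ is compactly induced from the trivial representation of a compact open subgroup $J$. Let $W_0$ be the subspace of functions supported on $M^0$. Then $W=\bigoplus_{m\in L}mW_0$. So $\Phi(W)$ is the free $R$-module on $\mathrm{Hom}_{M^0}(\rho,W_0)$. This space has the same dimension as $\mathrm{Hom}_{M^0}(W_0,\rho)=\rho^J$, which is finite.

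For (iii), let $\mathrm{tr}$ be the trace of the regular representation of the finite-dimensional semisimple algebra $\mathrm{End}_{M^0}(\rho)$. The pairing $(\varphi,f)\mapsto\mathrm{tr}(\varphi\circ f)$ identifies $\mathrm{Hom}_{M^0}(W,\rho)$ with the full dual of $\Phi(W)$. Indeed, by the splitting recalled above, it suffices to check this when $W$ is replaced by an irreducible summand of $\rho|_{M^0}$, where it is clear.

The trace is invariant under conjugation by $M$. So $\varphi$ is an $M$-map to $\rho\psi$ if and only if the corresponding linear form transforms under $L$ by $\psi$. ∎

**4.2.** Let $P$ be the parabolic subgroup with Levi factor $M$ opposite to $Q$.

**Proposition 4.2.** *We have $\mathrm{Ext}^i_G(i_P\rho,V)=0$ for $i\neq c$. The dual of $\mathrm{Ext}^c_G(i_P\rho,V)$ is $\mathrm{Hom}_G(V,i_Q\rho)$.*

*Proof.* Put $E=\Phi(r_QV)$ and $E_n=\Phi(r_QV_n)$. Second adjointness and Lemma 4.1(i) give
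$$\mathrm{Ext}^i_G(i_P\rho,V)=\mathrm{Ext}^i_R(R/\mathfrak m_1,E).$$

The functor $r_Q$ preserves finite generation, so $E_n$ is a finitely generated $R$-module. By Lemma 4.1(iii) and Frobenius reciprocity, its fibre at $\psi\in\Psi_u$ has dimension $\dim B_\psi$.

The fibre dimension equals the generic rank of $E_n$ on a non-empty Zariski open subset of $\Psi$. Every neighbourhood of $1$ in $\Psi_u$ is Zariski dense, so it meets this subset. By Proposition 3.1, the fibre at $1$ has dimension at most the generic rank. As $R$ is a domain, Nakayama's lemma shows that the localisation of $E_n$ at $\mathfrak m_1$ is free.

The ideal $\mathfrak m_1$ is generated by a regular sequence of length $c$. The groups $\mathrm{Ext}^i_R(R/\mathfrak m_1,-)$ are computed by the corresponding Koszul complex. They depend only on the localisation at $\mathfrak m_1$, and they commute with increasing unions. For $i\neq c$ they therefore vanish on each $E_n$, and hence on $E$.

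In degree $c$ the Koszul cohomology is $E/\mathfrak m_1E$. Its dual is $\mathrm{Hom}_G(V,i_Q\rho)$ by Lemma 4.1(iii). ∎

**4.3.** For any cuspidal pair $(M,\rho)$, let $\mathcal A(M,\rho)$ be the category of representations of $G$ of finite length all of whose irreducible subquotients have cuspidal support $(M,\rho)$. When $\rho$ is unitary, its objects are tempered by §1.3.

**Corollary 4.3.** *Let $\rho$ be unitary and $\pi\in\mathcal A(M,\rho)$. Then $\mathrm{Ext}^i_G(\pi,V)=0$ for $i\neq c$.*

*Proof.* In a given degree, it is enough to treat irreducible $\pi$.

For $i<c$ we use increasing induction on $i$, starting from $i=-1$. There is an exact sequence
$$0\to\pi_1\to i_P\rho\to\pi\to0$$
for some $P$ with Levi factor $M$, and $\pi_1\in\mathcal A(M,\rho)$. The group $\mathrm{Ext}^i_G(\pi,V)$ lies between $\mathrm{Ext}^{i-1}_G(\pi_1,V)$ and $\mathrm{Ext}^i_G(i_P\rho,V)$ in the long exact sequence. Both are zero.

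For $i>c$ we use decreasing induction, starting above the homological dimension. Embed $\pi$ in some $i_P\rho$, with quotient $\pi_2$. Then $\mathrm{Ext}^i_G(\pi,V)$ lies between $\mathrm{Ext}^i_G(i_P\rho,V)$ and $\mathrm{Ext}^{i+1}_G(\pi_2,V)$. Again both are zero. ∎

**Theorem 4.4.** *Let $\rho$ be unitary, let $\pi\in\mathcal A(M,\rho)$, and let $\pi'$ be tempered of finite length. The restriction map*
$$\mathrm{Ext}^i_H(\pi,\pi')\to\mathrm{Ext}^i_\Gamma(\pi,\pi')$$
*is bijective for $i\neq c$ and injective for $i=c$. If $\pi=i_P\rho$, its cokernel in degree $c$ is a direct sum indexed by the summands $\tau_j$ of (1.1), and the $j$-th term has dual $\mathrm{Hom}_G(\tau_j\otimes\pi',i_{\bar P}\rho)$.*

*Proof.* Apply Corollary 4.3 and Proposition 4.2 to each term in Lemma 1.1. ∎

**Example 4.5.** Let $G=\mathrm{PGL}_2(F)$ with $F$ of characteristic $0$, and let $\pi=\pi'$ be a unitary principal series representation induced from a unitary character. Here $c=1$. By Prasad's theorem on trilinear forms [13], the space $\mathrm{Hom}_G(\tau\otimes\pi,\pi)$ has dimension $1$ for every infinite-dimensional irreducible $\tau$. So each $\tau_j$ contributes a line to $\mathrm{Ext}^1_\Gamma(\pi,\pi)$, and this space is infinite-dimensional.

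**4.4.** The conclusion of Theorem 4.4 is algebraic, so it spreads beyond the unitary locus.

**Corollary 4.6.** *Let $\rho$ be unitary. There is a countable union $Z$ of hypersurfaces in $\Psi$ such that, for $\psi\notin Z$ and $\pi,\pi'\in\mathcal A(M,\rho\psi)$, restriction from $H$ to $\Gamma$ is bijective on $\mathrm{Ext}^i(\pi,\pi')$ for all $i\neq c$.*

*Proof.* The space of $\rho$ has countable dimension, and each vector has a countable orbit. So $\rho$ has a model over a countable subfield $k$ of $\mathbb C$. We may assume that $k$ contains the square root of the residual characteristic.

Identify $\Psi$ with $(\mathbb C^\times)^c$ by means of a basis of $L$. Let $Z$ be the set of points whose coordinates are algebraically dependent over $k$. There exists $\psi_0\in\Psi_u$ outside $Z$. For any $\psi\notin Z$ there is an automorphism $\alpha$ of $\mathbb C$ over $k$ sending $\psi_0$ to $\psi$.

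Extension of scalars along $\alpha$ is an equivalence on the categories of representations of $G$, $H$ and $\Gamma$. It commutes with restriction and with parabolic induction, and carries $\mathcal A(M,\rho\psi_0)$ onto $\mathcal A(M,\rho\psi)$. It remains to apply Theorem 4.4 to $\rho\psi_0$. ∎

## 5. Rigidity

We now bring in the supercuspidal representations, and then prove assertion (iii) of the theorem.

**5.1.** The centre of $G$ is finite. So a representation $\pi$ of finite length splits uniquely as $\pi_{\rm sc}\oplus\pi_{\rm nc}$, where $\pi_{\rm sc}$ is a direct sum of irreducible supercuspidal representations and $\pi_{\rm nc}$ has no supercuspidal subquotient. Let $d(\pi_{\rm sc})$ be the sum of the formal degrees of the summands of $\pi_{\rm sc}$.

**Theorem 5.1.** *Suppose that $\Gamma$ is torsion-free. Two representations $\pi,\pi'$ of finite length are isomorphic over $\Gamma$ if and only if $d(\pi_{\rm sc})=d(\pi'_{\rm sc})$ and $\pi_{\rm nc}$, $\pi'_{\rm nc}$ are isomorphic over $H$.*

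*Proof.* An irreducible supercuspidal representation $\sigma$ is compactly induced from an irreducible representation $\lambda$ of a compact open subgroup $J$. For $\mathrm{PGL}_m(D)$ see [18], and in general [12, Theorem 1.1]. Its formal degree is $\dim\lambda/\mathrm{vol}(J)$.

The group $\Gamma$ acts freely on $G/J$, with $\mathrm{vol}(\Gamma\backslash G)/\mathrm{vol}(J)$ orbits. Hence $\pi_{\rm sc}$ is a free $\mathbb C[\Gamma]$-module of rank $d(\pi_{\rm sc})\,\mathrm{vol}(\Gamma\backslash G)$. This shows that the conditions are sufficient.

Conversely, by Theorem 2.3(iii), a $\Gamma$-isomorphism from $\pi$ to $\pi'$ maps $\pi_{\rm nc}$ into $\pi'_{\rm nc}$, and similarly for its inverse. So these two summands are isomorphic over $\Gamma$, hence over $H$ by Theorem 2.3(i). The quotients $\pi_{\rm sc}$ and $\pi'_{\rm sc}$ are isomorphic over $\Gamma$ too. Taking coinvariants shows that their ranks agree. ∎

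This is the only place where compact induction of supercuspidal representations is used.

**5.2.** Suppose from now on that $H=G$. Let $(M,\rho)$ be a cuspidal pair with $\rho$ unitary and $c\geq2$. Let $\psi\in\Psi$ be either unitary or outside the set $Z$ of Corollary 4.6, and put $\mathcal A=\mathcal A(M,\rho\psi)$.

**Theorem 5.2.** *Restriction from $\mathcal A$ to the category of $\mathbb C[\Gamma]$-modules is fully faithful, and its essential image is closed under extensions.*

*Proof.* Since $c\geq 2$, Theorem 4.4 and Corollary 4.6 apply in degrees $0$ and $1$. Degree $0$ gives full faithfulness. By degree $1$, any extension of $\mathbb C[\Gamma]$-modules between two objects of $\mathcal A$ is the restriction of a smooth extension. The latter belongs to $\mathcal A$. ∎

**Corollary 5.3.** *Let $S$ be a finite-dimensional commutative local $\mathbb C$-algebra, with maximal ideal $\mathfrak n$. Let $E$ be an $S[\Gamma]$-module, free over $S$, such that $E/\mathfrak nE$ is the restriction of some $\pi\in\mathcal A$. Then the action of $\Gamma$ on $E$ extends uniquely to a smooth $S$-linear action of $G$ lifting $\pi$.*

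*Proof.* The filtration $(\mathfrak n^jE)$ is finite, and its graded pieces $(\mathfrak n^j/\mathfrak n^{j+1})\otimes\pi$ are finite sums of copies of $\pi$. By Theorem 5.2 and induction on the length of the filtration, $E$ is the restriction of an object of $\mathcal A$.

The elements of $S$ act by $\Gamma$-maps, and the reduction $E\to\pi$ is a $\Gamma$-map. By full faithfulness they are all $G$-maps. This proves existence.

Any smooth $S$-linear action lifting $\pi$ makes $E$ an object of $\mathcal A$, by the same filtration. Given two such actions extending that of $\Gamma$, the identity of $E$ is a $\Gamma$-map between them, hence a $G$-map. ∎

For example, let $\Gamma$ be any cocompact lattice in $\mathrm{SL}_m(D)$. Corollary 5.3 applies to every subquotient of a representation induced from a unitary supercuspidal representation of a Levi subgroup with at least three blocks.
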